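# A proof of Baxter's eight-vertex free energy and of the exact gap of the XYZ chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Baxter's formula for the free energy of the zero-field eight-vertex model and the Johnson–Krinsky–McCoy formula for the spectral gap of the XYZ chain, without any smallness assumption on the couplings. Both rest on a description of all $2^N$ eigenvalues of the non-critical transfer matrix. Up to an exponentially small relative error, each eigenvalue is an explicit bulk factor times a finite Blaschke product on an annulus. No Bethe ansatz is used.

## 1. Introduction

Baxter computed the free energy of the eight-vertex model, the ground state energy of the XYZ chain and the interfacial tension [2, 3]. Johnson, Krinsky and McCoy computed the gap and the correlation length [13]. These derivations assume which solutions of the functional equations occur and where their zeros lie. The inversion-relation method [21, 14] makes similar analyticity assumptions. A gap is particularly hard to justify in this way, since every eigenvalue has to be controlled.

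**Previous rigorous results.** To my knowledge, the best results are the following.

- The free-fermion case is completely solved [10, 18], and so is the gap of the ferromagnetic XXZ chain [15].
- For the six-vertex model and the XXZ chain, the free energy and ground state energy are proved [22, 16, 9]. In the massive regime, ratios of the leading eigenvalues of different magnetisation sectors [8], Néel order [1] and the staggered polarisation [6] are also proved. Even there, the subdominant state has not been rigorously identified among the Bethe states [6, §1.5.3].
- Perturbative methods treat strong anisotropy [7] and a neighbourhood of the free-fermion critical point [5].
- At finite size, Niccoli and Terras [19] characterise the spectrum of twisted and odd chains with generic inhomogeneities. For the homogeneous even chain, a $Q$-system is conjectured to be complete in [12]. Neither work gives the large-$N$ asymptotics.

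**What is new.** We prove Baxter's free energy for all positive weights, and his ground state energy for all couplings. Throughout the non-critical regime, including the regime with bound states, we prove the exact XYZ gap. We also obtain the interfacial tension and transfer-matrix correlation length of the isotropic model. The continuously varying exponent $\pi/2\mu$ of the gap follows for every $\mu\in(0,\pi)$. The formulas are those predicted in [2, 3, 13]. The contribution is their proof beyond the cases above, together with Theorem A on the whole spectrum.

**Method.** The starting point is the idea of Niccoli and Terras [19] that the entire spectrum of the Pauli-twisted transfer matrices is governed by quasi-periodicity and by $N$ identities
$$t(\xi_j)\,t(\xi_j-\eta)=\pm\det\nolimits_q(\xi_j).$$
We read these identities as $N$ zeros of a single function on a cylinder. In the homogeneous chain they merge into one zero of order $N$. We show that this function is bounded by $3$ on the boundary of the cylinder, for every eigenvalue and every $N$. Schwarz's lemma then makes it exponentially small inside.

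We reprove the identities in the form needed. The boundary bound combines fusion [17] with a unitarity property of the kind found by Sklyanin [20]. Asymptotic inversion identities in the weaker Hilbert–Schmidt sense appear in [11].

## 2. Statements

For $\ell>0$, let $k_\ell\in(0,1)$ be the elliptic modulus with nome $e^{-2\ell}$, and let $K_\ell$ be its complete elliptic integral. With theta functions of that nome, put
$$S_\ell(u)=\frac{\theta_1(iu)}{i\,\theta_4(iu)}=-i\sqrt{k_\ell}\,\operatorname{sn}(2iK_\ell u/\pi,k_\ell).$$
Fix $0<\eta<L$, write $S=S_L$, and set
$$\gamma=\min(\eta,L-\eta).$$
Baxter's weights and $R$-matrix are
$$a=\frac{S(\eta-u)}{S(\eta)},\quad b=\frac{S(u)}{S(\eta)},\quad c=1,\quad d=S(u)S(\eta-u),\qquad
R(u)=\begin{pmatrix}a&0&0&d\\0&b&c&0\\0&c&b&0\\d&0&0&a\end{pmatrix}.$$
Up to scale, the values $0<u<\eta<L$ give all positive weights with $c>a+b+d$ [4, §§10.4, 10.7]. We also allow $L=\infty$, where $a=\sinh(\eta-u)/\sinh\eta$, $b=\sinh u/\sinh\eta$ and $d=0$.

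For a twist $\tau\in\{1,\sigma^x,\sigma^y,i\sigma^z\}$, define on $\mathcal H=(\mathbb C^2)^{\otimes N}$
$$T(u)=\operatorname{tr}_0\,\tau_0R_{0N}(u)\cdots R_{01}(u).$$
These operators commute and are normal (§3). An *eigenvalue* $t$ means the function of $u$ attached to a vector of a joint eigenbasis.

We have $T(0)^{-1}T'(0)=-H-NJ_z$, where
$$H=\sum_{j=1}^N\big(J_z\sigma^z_j\sigma^z_{j+1}-J_x\sigma^x_j\sigma^x_{j+1}-J_y\sigma^y_j\sigma^y_{j+1}\big),$$
the last bond is twisted by $\tau$, and
$$J_z=\frac{S'(\eta)}{2S(\eta)},\qquad J_{x,y}=S'(0)\,\frac{1\pm S(\eta)^2}{2S(\eta)}.$$
For $L<\infty$ these relations are inverted by
$$S(\eta)^2=\frac{J_x-J_y}{J_x+J_y},\qquad \frac{(1-k_L)^2}{4k_L}=\frac{J_z^2-J_x^2}{J_x^2-J_y^2}.\tag{1}$$
Including $L=\infty$, we obtain up to scale all couplings with $J_z>J_x>0$ and $-J_x<J_y\le J_x$.

On an even periodic chain, permuting the couplings or reversing two of their signs is a unitary equivalence. So we cover every chain in which one coupling is strictly largest in modulus, except the already solved ferromagnetic XXZ case $J_y=-J_x$. The regime with bound states is $J_y<0$, that is, $\gamma<\eta$.

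Put $A_m=4\sinh^2(m(L-\eta))/\sinh(2mL)$, which is $2e^{-2m\eta}$ when $L=\infty$. Define
$$\log\kappa(u)=\sum_{m\ge1}A_m\frac{\sinh(mu)\sinh(m(\eta-u))}{m\cosh(m\eta)},\qquad e_0=-J_z-\sum_{m\ge1}A_m\tanh(m\eta).$$
Let $\mathcal C=\{0\le\operatorname{Re}u\le\eta\}/i\pi\mathbb Z$ and $\delta_N=3k_\gamma^{N/2}$.

**Theorem A (all eigenvalues).** There is a constant $C$, depending only on $\gamma$, such that the following holds for $N\ge C$ and every twist. No eigenvalue $t$ vanishes on $\partial\mathcal C$. Let $z_1,\dots,z_n$ be the zeros of $t$ in $\mathcal C$, with multiplicity.

1. The zeros are invariant under $z\mapsto\eta-\bar z$, and
$$\gamma/2-C/N\le\operatorname{Re}z_j\le\eta-\gamma/2+C/N.$$
2. For $0\le\operatorname{Re}u\le\eta$,
$$t(u)=\zeta\,\kappa(u)^N e^{g(u)}\prod_{j=1}^nS_\eta(u-z_j),$$
where $\zeta^2=(-1)^n$, $|g|+|g'|\le Ce^{-N/C}$ and $|\operatorname{Re}g|\le\delta_N$.
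3. We have $n\equiv N \pmod 2$ if $\tau$ is diagonal, and $n\equiv N+1\pmod 2$ otherwise. Each such $n$ occurs for exactly $2\binom Nn$ eigenvalues, counted with multiplicity.
4. When $n=1$ is allowed, every point of the circle $\operatorname{Re}z=\eta/2$ is within $O_{\eta,L}(1/N)$ of the zero of an eigenvalue with $n=1$.

**Theorem B (eight-vertex model).**

1. Let $0<u<\eta$, and let $Z_{M,N}$ be the partition function on the $M\times N$ torus. As $M\ge N\to\infty$ through even integers,
$$\log Z_{M,N}=MN\log\kappa(u)+\log2+O(Mk_\gamma^{N/2})+o(1).$$
For arbitrary positive $a,b,c,d$, the limit of $(MN)^{-1}\log Z_{M,N}$ over even tori exists. It is Baxter's formula, that is, the extension of $\log\kappa$ by scaling, the symmetries of the model and continuity.
2. Let $u=\eta/2$, so that $a=b$, and let $N\to\infty$ be even. Let $\Lambda_0\ge\Lambda_1\ge\cdots$ be the moduli of the eigenvalues for $\tau=1$, and let $\Lambda^x$ be the largest modulus for $\tau=\sigma^x$. Then
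$$\frac{\Lambda_1}{\Lambda_0}=1-O(\delta_N),\qquad
\frac{\Lambda_2}{\Lambda_0}\to\Big|S_\eta\Big(\frac{\eta-\gamma+i\pi}{2}\Big)\Big|^2<1,\qquad
\frac{\Lambda^x}{\Lambda_0}\to\sqrt{k_\eta}.$$

The last two limits give the correlation length and the interfacial tension.

**Theorem C (XYZ chain).** Let $E_0\le E_1\le\cdots$ be the eigenvalues of the periodic Hamiltonian. Put $k=k_\eta$ and $\alpha_*=S_\eta(\gamma/2)^2$. For even $N$, both $E_0$ and $E_1$ equal $Ne_0+O(e^{-N/C})$, and
$$\lim_{N\to\infty}(E_2-E_0)=\Delta:=\frac{4K_\eta}{\pi}\,\frac{1-k^2}{\sqrt{1+k^2+k(\alpha_*+\alpha_*^{-1})}}>0.$$
For $J_y\ge0$ this is $\Delta=4K_\eta(1-k)/\pi$. For odd $N$, $E_0-Ne_0\to2K_\eta(1-k)/\pi$.

Since $E_0/N$ is uniformly Lipschitz in the couplings, the ground state energy per site follows for all real couplings by continuity.

**Corollary D.** Fix $J_x>|J_y|$ and write $J_y/J_x=\cos\mu$ with $0<\mu<\pi$. As $J_z\downarrow J_x$, the gap is $(J_z-J_x)^{\pi/(2\mu)+o(1)}$.

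Below, $C$ denotes positive constants independent of the lattice size and of the eigenvalue.

## 3. Preliminaries

### The function $S_\ell$

The following are standard properties of $\operatorname{sn}$. The function $S_\ell$ is odd. It has simple zeros at $2\ell\mathbb Z+i\pi\mathbb Z$ and simple poles at their translates by $\ell$. It increases from $0$ to $\infty$ on $[0,\ell)$, and
$$S_\ell(u+i\pi)=-S_\ell(u),\qquad S_\ell(\ell\pm u)=\mp1/S_\ell(u),$$
$$S_\ell(x+y)S_\ell(x-y)=\frac{S_\ell(x)^2-S_\ell(y)^2}{1-S_\ell(x)^2S_\ell(y)^2},\qquad
S_\ell'^{\,2}=\Big(\frac{2K_\ell}{\pi}\Big)^2(k_\ell+S_\ell^2)(1+k_\ell S_\ell^2).$$

For real $x,v$, put $\alpha=S_\ell(x)^2$ and $\beta=|S_\ell(iv)|^2$. Then $0\le\beta\le k_\ell$, with $\beta=k_\ell$ exactly when $v\equiv\pi/2\pmod\pi$. The addition formula gives
$$|S_\ell(x+iv)|^2=\frac{\alpha+\beta}{1+\alpha\beta}=1-\frac{(1-\alpha)(1-\beta)}{1+\alpha\beta}.\tag{2}$$
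This equals $1$ for $x=\pm\ell/2$. For $|x|<\ell/2$ it is less than $1$, and strictly increasing in $\alpha$ and in $\beta$.

We also use the expansions
$$\log\theta_1(iu)=\text{const}+u-\sum_{m\ge1}\frac{\cosh 2m(\ell-u)}{m\sinh2m\ell},\qquad
\log\theta_4(iu)=\text{const}-\sum_{m\ge1}\frac{\cosh2mu}{m\sinh2m\ell},\tag{3}$$
valid for $0<\operatorname{Re}u<2\ell$ and $|\operatorname{Re}u|<\ell$ respectively. They show that, for $0<x<\ell$, the argument of $S_\ell(x+iv)$ increases by $\pi$ as $v$ runs over $[0,\pi]$.

Let $\varepsilon=S_\eta'/S_\eta$. Differentiating (2) with $\ell=\eta$ gives, for $0<x<\eta$,
$$\operatorname{Re}\varepsilon(x+iv)=\partial_v\arg S_\eta(x+iv)=\frac{\alpha'(x)(1-\beta^2)}{2(\alpha+\beta)(1+\alpha\beta)}>0.\tag{4}$$
This is even and $\pi$-periodic in $v$, so $\arg S_\eta(x+i\pi/2)=\pi/2$. It is decreasing in $\beta$. Its minimum over $v$ is therefore attained at $v=\pi/2$ and, with $k=k_\eta$, equals
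$$\frac{2K_\eta}{\pi}\,\frac{1-k^2}{\sqrt{1+k^2+k(\alpha+\alpha^{-1})}}.\tag{5}$$
Hence the minimum of $\operatorname{Re}\varepsilon$ on $\gamma/2\le\operatorname{Re}z\le\eta-\gamma/2$ is $\Delta/2$. It is attained at
$$z_-=\tfrac12(\gamma+i\pi),\qquad z_+=\eta-\bar z_-.$$

### The $R$-matrix

Let $P$ be the flip of two tensor factors, and let $\check R=PR=RP$. Then $\check R(0)=1$, and the Yang–Baxter equation [4] reads
$$\check R_1(u)\check R_2(u+v)\check R_1(v)=\check R_2(v)\check R_1(u+v)\check R_2(u),$$
where $\check R_i$ acts on factors $i,i+1$. The eigenvalues of $\check R$ are $a\pm d$ and $1\pm b$, in a fixed orthonormal basis. The addition formula therefore gives
$$R(u)R(-u)=\rho(u):=1-b(u)^2.$$
By inspection, $R$ commutes with $\sigma\otimes\sigma$ for each Pauli matrix $\sigma$, and
$$R(u)^\dagger=R(\bar u),\qquad R(u)^{t_1}=R(u)^{t_2}=\sigma_1^xR(\eta-u)\sigma_1^x,\qquad R(u+i\pi)=-\sigma_1^zR(u)\sigma_1^z.\tag{6}$$
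The $T(u)$ commute by the Yang–Baxter equation. Our twists satisfy $\sigma^x\bar\tau\sigma^x=\tau$, so
$$T(u)^\dagger=T(\eta-\bar u),\qquad T(u+i\pi)=\pm T(u).\tag{7}$$
In particular there is an orthonormal joint eigenbasis. The operator $T(0)$ is the twisted shift, and $T(0)^{4N}=1$. The weights are holomorphic for $\eta-L<\operatorname{Re}u<L$.

At fixed $N$, the unordered list of eigenvalues depends continuously on the parameters. Indeed, along a convergent sequence of parameters, a subsequence of orthonormal joint eigenbases converges to a joint eigenbasis of the limit.

Comparing zeros, poles and the value at $0$ gives, with nome $e^{-2L}$,
$$\rho(u)=\frac{\theta_4(0)^2\,\theta_1(i\eta+iu)\,\theta_1(i\eta-iu)}{\theta_4(iu)^2\,\theta_1(i\eta)^2}.$$
By (3), $\log\rho(u)=-2\sum_m A_m\sinh^2(mu)/m$ for $|\operatorname{Re}u|<\eta$. The function $\kappa$ is holomorphic, zero-free and $i\pi$-periodic on $-\eta<\operatorname{Re}u<2\eta$, and
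$$\kappa(u)\kappa(-u)=\rho(u),\qquad\kappa(\eta-u)=\kappa(u),\qquad\kappa(0)=1.\tag{8}$$

### Duality

For $L<\infty$, a tilde denotes the model with $\eta$ replaced by $L-\eta$. From $S(L-u)=1/S(u)$ we get
$$(a,b,c,d)(-u)=(1,-\tilde d,\tilde a,-\tilde b)(u)/\tilde a(u).$$
Equivalently,
$$\tilde a(u)R_{0j}(-u)=\sigma_j^y\tilde R_{0j}(u)\sigma_0^y=\sigma_0^y\tilde R_{0j}(u)\sigma_j^y.$$
Using the first form for even $j$ and the second for odd $j$ gives
$$T(-u)=\tilde a(u)^{-N}\,U_e\,\tilde T(u)\,U_o.\tag{9}$$
Here $U_e$ and $U_o$ are the products of $\sigma^y_j$ over even and odd sites, and $\tilde T$ has twist $\tau(\sigma^y)^N$. Also $\tilde\rho(u)=\tilde a(u)\tilde a(-u)\rho(u)$.

## 4. The inversion estimate

Define the $i\pi$-periodic function
$$Y(u)=\rho(u)^{-N}T(u)T(u+\eta)=\rho(u)^{-N}T(u)T(-\bar u)^\dagger.$$
It is holomorphic for $|\operatorname{Re}u|<\gamma$.

**Proposition 1.** For every $N$ and every twist,
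$$\|Y(u)-1\|\le3\,|S_\gamma(u)|^N\qquad\text{for }|\operatorname{Re}u|\le\gamma/2.$$

*Proof.* Assume first that $2\eta<L$, so that $\gamma=\eta$. Put
$$\omega={\uparrow\downarrow}+{\downarrow\uparrow},\qquad \Pi=\check R(\eta)=\omega\omega^\dagger,\qquad G=\check R(-\eta).$$
The Hermitian matrix $G$ annihilates $\omega$. Its other eigenvalues are $2$ and $(1\pm S(\eta)^2)S(2\eta)/S(\eta)$. They are positive because $2\eta<L$; for $L=\infty$ the last two equal $2\cosh\eta$. So $G$ defines an inner product on the three-dimensional space
$$W=(\mathbb C^2\otimes\mathbb C^2)/\mathbb C\omega.$$

*Fusion.* Take two auxiliary spaces $0,0'$ and set
$$X_j(u)=R_{0j}(u)R_{0'j}(u+\eta),\qquad \hat X_j(u)=R_{0j}(u+\eta)R_{0'j}(u).$$
The Yang–Baxter equation gives $GX_j=\hat X_jG$.

For every $2\times2$ matrix $B$ we have $(\sigma^xB^t\sigma^x)_{0'}\,\omega=B_0\,\omega$. With (6), this gives
$$X_j(u)(\omega\otimes\psi)=R_{0j}(u)R_{0j}(-u)(\omega\otimes\psi)=\rho(u)\,\omega\otimes\psi,\qquad(\tau\otimes\tau)\omega=\omega.$$
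Thus $\rho^{-N}(\tau\otimes\tau)X_N\cdots X_1$ is the identity on $\omega\otimes\mathcal H$. It induces an operator $\mathcal M(u)$ on $W\otimes\mathcal H$. Tracing over the auxiliary spaces, we find
$$Y(u)-1=\operatorname{tr}_W\mathcal M(u).\tag{10}$$

*The $N$ inversion identities.* The range of $X_j(0)=P_{0j}\Pi_{0'j}$ lies in $\omega\otimes\mathcal H$. So each of the $N$ factors induces zero on the quotient at $u=0$, and $Y(u)-1=O(u^N)$. This is the homogeneous form of the identities of [19, Proposition 2.1].

*The boundary bound.* Let $\operatorname{Re}u=-\eta/2$. Then $\bar u=-u-\eta$, and
$$X_j^\dagger=R_{0'j}(-u)R_{0j}(-u-\eta),\qquad X_j^\dagger GX_j=X_j^\dagger\hat X_jG=\rho(u)\rho(u+\eta)G=|\rho(u)|^2G.$$
The unitary $\tau\otimes\tau$ commutes with $G$. Hence $\mathcal M(u)$ is unitary on $W\otimes\mathcal H$, and (10) gives $\|Y(u)-1\|\le\dim W=3$. Since $Y(-\bar u)=Y(u)^\dagger$, the same bound holds on $\operatorname{Re}u=\eta/2$.

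*Schwarz's lemma.* The function $(Y-1)/S_\eta^N$ is holomorphic on $|\operatorname{Re}u|\le\eta/2$. Its norm is $i\pi$-periodic, and by (2) it is at most $3$ on the boundary. The maximum principle proves the claim.

The case $2\eta=L$ follows by letting $L\downarrow2\eta$. If $2\eta>L$, then (9) gives $Y(-u)=U_e\tilde Y(u)U_e^{-1}$, because a phase in the twist cancels in $T(u)T(-\bar u)^\dagger$. The first case applies to $\tilde Y$. ∎

For an eigenvalue $t$, write $y(u)=\rho(u)^{-N}t(u)t(u+\eta)-1$. Proposition 1 and (2) give, with $C=C(\gamma)$,
$$|y(iv)|\le\delta_N,\qquad|y(u)|\le3\exp\!\big(-N(\gamma/2-|\operatorname{Re}u|)/C\big)\quad\text{for }|\operatorname{Re}u|\le\gamma/2.\tag{11}$$

## 5. Proof of Theorem A

Take $N$ so large that $\delta_N\le1/2$ and that (11) gives $|y|\le1/2$ on $|\operatorname{Re}u|\le\gamma/4$. By (7) and (8),
$$|t(iv)/\kappa(iv)^N|^2=|t(\eta+iv)/\kappa(\eta+iv)^N|^2=1+y(iv).\tag{12}$$
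So $t$ has no zeros on $\partial\mathcal C$.

**Part 1.** The symmetry follows from (7). If $t(z)=0$ and $0\le\operatorname{Re}z\le\gamma/2$, then $y(z)=-1$. By (11), $\operatorname{Re}z\ge\gamma/2-C/N$. The upper bound follows by symmetry.

**Part 2.** Expand $\log(1+y(u))=\sum_{m\in\mathbb Z}l_me^{2mu}$. By (11), $|l_m|\le Ce^{-N/C}e^{-|m|\gamma/2}$. Define
$$g(u)=\sum_{m\in\mathbb Z}\frac{l_m\,e^{2mu}}{1+e^{2m\eta}}.$$
Then $|g|+|g'|\le Ce^{-N/C}$ on $\mathcal C$, and $g(iv)+g(\eta+iv)=\log(1+y(iv))$. Since $l_{-m}=\bar l_m$, we also have
$$\operatorname{Re}g(iv)=\operatorname{Re}g(\eta+iv)=\tfrac12\log(1+y(iv)).$$
The maximum principle gives $|\operatorname{Re}g|\le\delta_N$.

Let $B(u)=\prod_jS_\eta(u-z_j)$. It is holomorphic on the closed strip and has the same zeros there as $t$. We have
$$|S_\eta(iv-z)\,S_\eta(iv-\eta+\bar z)|=1,\qquad B(u)B(u+\eta)=(-1)^n.$$
By the symmetry of the zeros, $|B|=1$ on $\partial\mathcal C$.

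The function $t/(\kappa^NBe^g)$ is holomorphic and zero-free. Its modulus is periodic and equals $1$ on the boundary, by (12). It is therefore a constant $\zeta$. Evaluating $t(iv)t(\eta+iv)$ gives $\zeta^2=(-1)^n$.

**Part 3.** By (7) and the argument principle,
$$n=-\frac1\pi\big[\arg t(iv)\big]_{v=0}^{v=\pi}.\tag{13}$$
Replace $(\eta,L)$ by $(s\eta,sL)$ and let $s$ increase from $1$ to $\infty$, with $N$ fixed. Then $\delta_N$ decreases, so $t(iv)$ never vanishes. Also $t(0)$ remains a $4N$-th root of unity. By continuity, the multiset of pairs $(n,t(0))$ does not depend on $s$.

As $s\to\infty$, the product formulas for the theta functions give $(a,b,c,d)(iv)\to(e^{-iv},0,1,0)$ uniformly in $v$. Hence
$$T(iv)\to T(0)\,e^{-iv\mathcal N}.$$
Here $\mathcal N$ counts the bonds with parallel spins, where one spin of the last bond is reversed if $\tau$ is off-diagonal. By (13), $n$ is the eigenvalue of $\mathcal N$. There are $2\binom Nn$ configurations with $\mathcal N=n$ when $n$ has the stated parity, and none otherwise.

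**Part 4.** On the subspace $\mathcal N=1$, the shift $T(0)$ moves the unique parallel bond by one site. Conjugating it by $e^{2\pi ij/N}$, where $j$ is the position of that bond, multiplies it by $e^{2\pi i/N}$. So the set of values $t(0)$ with $n=1$ is invariant under multiplication by $e^{2\pi i/N}$, for every $s$.

A single zero $z$ lies on $\operatorname{Re}z=\eta/2$, by symmetry. Part 2 gives
$$t(0)^2=-S_\eta(z)^2\,(1+O(e^{-N/C})).$$
By (2)–(4), $z\mapsto S_\eta(z)^2$ is a diffeomorphism from that circle onto the unit circle. The claim follows. ∎

## 6. A state at the edge of the spectrum

Theorem A will give the lower bound $\Delta$ on the gap. The matching upper bound needs the following existence statement.

**Proposition 2.** Let $\tau=1$. For large even $N$ there is an eigenvalue with $n=2$ whose zeros tend to $z_-$ and $z_+$ in $\mathcal C$ as $N\to\infty$.

### 6.1. The case $\gamma=\eta$

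We compute torus partition functions in both directions. Put $k=k_\eta$. Let $F_N$ and $F_N^x$ be the Hermitian matrices $T(\eta/2)/\kappa(\eta/2)^N$ with twists $1$ and $\sigma^x$. For even $M,N$, exchanging rows and columns gives
$$Z:=\operatorname{tr}F_N^M=\operatorname{tr}F_M^N,\qquad Z^x:=\operatorname{tr}(F_N^x)^M=\operatorname{tr}(\Gamma F_M^N).$$
Here $\Gamma=(\sigma^x)^{\otimes M}$ commutes with the transfer matrices. Put $r=k^{M/2}$. Assume that $M$ is large and $M^2\le N\le1/r$.

*Rows.* By Theorem A and (2), an eigenvalue $f$ of $F_N$ or $F_N^x$ with $n$ zeros satisfies
$$|f|\le e^{\delta_N}\big(\sqrt k\,(1+C/N)\big)^n,\qquad\text{so}\qquad 0\le f^M\le2(2r)^n.$$
The eigenvalues with $n\ge n_0$ therefore contribute $O((Nr)^{n_0})$ to the trace. If $n=0$, then $f^M=1+O(r^4)$. By part 4 of Theorem A, some eigenvalue of $F_N^x$ has $f^M\ge r/2$. If $\lambda_N$ is the largest $|f|$ with $n=2$, we obtain
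$$-Cr^4\le Z-2\le N^2\lambda_N^M+C(Nr)^4,\qquad r/2\le Z^x\le CNr.\tag{14}$$

*Columns.* The two eigenvalues of $F_M$ with $n=0$ have moduli $e^{p_1},e^{p_2}$ with $|p_i|\le3r$. All others have modulus at most $k+o(1)<\sqrt k$. Since $2^Mk^{N/2}\le r^4$,
$$Z=e^{Np_1}+e^{Np_2}+O(r^4),\qquad Z^x=\pm e^{Np_1}\pm e^{Np_2}+O(r^4).\tag{15}$$
The numbers $p_i$ and the signs depend only on $M$.

First take $N=M^2$. By (14), $Z^x\to0$, so the signs in (15) are opposite. The lower bound on $Z^x$ then gives $|p_1-p_2|\ge r/(8M^2)$. The lower bound on $Z$, together with $e^x\le1+x+x^2$ for small $x$, bounds $p_1+p_2$ from below. Thus, for every large even $M$,
$$p_1^2+p_2^2\ge\frac{r^2}{128M^4},\qquad p_1+p_2\ge-CM^2r^2.\tag{16}$$

Now let $N$ be any large even integer. Choose the least even $M$ with $r\le N^{-2}$. Then $M\asymp\log N$, so (14) and (15) apply. Using (16) and $e^x\ge1+x+x^2/4$ for small $x$, we get
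$$Z-2\ge\frac{N^2r^2}{512M^4}-CNM^2r^2-Cr^4\ge\frac{N^2r^2}{CM^4}.$$
Since $(Nr)^4\le r^2$, (14) gives $\lambda_N^M\ge k^M/(CM^4)$. Hence $\liminf\lambda_N\ge k$.

For the corresponding eigenvalue, each of the two factors $|S_\eta(\eta/2-z_j)|$ is at most $\sqrt k+O(1/N)$. So both tend to $\sqrt k$. By (2), both zeros tend to $(\eta+i\pi)/2=z_\pm$. ∎

### 6.2. The case $\gamma<\eta$

We follow a bound state from the ferromagnetic limit. Call the given period $L_0$, so that $L_0>2\gamma$. Keep $\gamma$ fixed, and let $L$ vary in the compact interval $[L_0,\infty]$, with $\eta=L-\gamma$. The dual model has parameters $(\gamma,L)$ and is also defined at $L=\infty$. All constants in this subsection are uniform in $L$.

**Lemma 3.** There is $w\in(0,\gamma/2)$ with $w<L_0-2\gamma$ such that every eigenvalue of the periodic dual model satisfies
$$|\tilde y(u)\,\tilde y(u-\gamma)|\le9\qquad\text{for }|\operatorname{Re}u-\gamma/2|\le w.$$

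*Proof.* We work in the dual model, drop the tildes, and use the notation of §4 with $\gamma$ in place of $\eta$. On four auxiliary spaces put
$$A(z)=\check R_2(z-\gamma)\check R_1(z)\check R_3(z)\check R_2(z+\gamma).$$
By the Yang–Baxter equation, $A(z)$ intertwines the product of four rows with arguments $(u+z,u+z+\gamma,u,u+\gamma)$ and the product with arguments $(u,u+\gamma,u+z,u+z+\gamma)$. The same equation gives
$$G_1A(z)=\check R_2(z)\check R_1(z-\gamma)\check R_3(z+\gamma)\check R_2(z)\,G_3,$$
and likewise with $1$ and $3$ exchanged. So $A(z)$ preserves
$$\mathcal K=\ker G_1+\ker G_3=\operatorname{ran}\Pi_1+\operatorname{ran}\Pi_3,$$
and it acts on the quotient by $\mathcal K$, which is $W\otimes W$.

We have $A(0)=G_2\Pi_2=0$. With $h=\check R'(0)$,
$$A'(0)=\check R_2'(-\gamma)\Pi_2+G_2(h_1+h_3)\Pi_2+G_2\check R_2'(\gamma).$$
For $i=1,3$, the operator
$$\check R_2(z-\gamma)\check R_i(z)\Pi_2=\Pi_i\check R_2(z)\check R_i(z-\gamma)$$
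has range in $\mathcal K$. So does its derivative at $0$, which is $\check R_2'(-\gamma)\Pi_2+G_2h_i\Pi_2$. Modulo operators with range in $\mathcal K$, we therefore have
$$A'(0)\equiv G_2\check R_2'(\gamma)-\check R_2'(-\gamma)\Pi_2=\rho'(\gamma)\ne0.$$
The equality comes from differentiating $\check R(-u)\check R(u)=\rho(u)$ at $u=\gamma$.

Hence $A(z)/(z\rho'(\gamma))$ induces an operator $D(z)=1+O(z)$ on $W\otimes W$. By compactness in $L$, we can choose $w$ so that $D(z)+D(z)^\dagger$ is positive definite for $|z|\le2w$. Here and below, adjoints refer to the inner product defined by $G$ on each copy of $W$.

Let $u_\pm=-\gamma/2\pm x+iv$, with $x,v$ real and $|x|\le w$. Analytic continuation of the unitarity of $\mathcal M$ gives $\mathcal M(u_\pm)^\dagger=\mathcal M(u_\mp)^{-1}$. Put $\mathcal U=\mathcal M_1(u_+)\mathcal M_2(u_-)$ on $W\otimes W\otimes\mathcal H$, and $D=D(2x)$. The intertwining relation is
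$$D\,\mathcal U=\mathcal M_1(u_-)\mathcal M_2(u_+)\,D=(\mathcal U^\dagger)^{-1}D.$$
So $\mathcal U^\dagger D\,\mathcal U=D$, and $\mathcal U$ is unitary for the product inner product defined by $(D+D^\dagger)\otimes1$. Its partial trace over $W\otimes W$ has norm at most $9$. By (10), $|y(u_+)y(u_-)|\le9$.

Finally, let $u=\gamma/2+x+iv$. Then $u-\gamma=u_+$ and $y(u)=\overline{y(-\bar u)}=\overline{y(u_-)}$. ∎

**Lemma 4.** Let $N$ be large, and suppose that $\tilde t$ has $N-2$ zeros modulo $i\pi$ in $0<\operatorname{Re}u<\gamma$. If $\tilde t(-z)=0$ and $|\operatorname{Re}z-\gamma/2|\le w/2$, then $|\operatorname{Re}z-\gamma/2|\le C/N$.

*Proof.* Since $\tilde y(-z)=-1$, the case $\operatorname{Re}z\le\gamma/2$ follows from (11).

For the other case, let $\Psi(u)=\tilde y(u)\tilde y(u-\gamma)-1$ on the strip $|\operatorname{Re}u-\gamma/2|<w$. Lemma 3 gives $|\Psi|\le10$. Both $1+\tilde y(u)$ and $1+\tilde y(u-\gamma)$ are holomorphic multiples of $\tilde t(u)$ there, so $\Psi$ is too. By Theorem A for the dual model, the $N-2$ zeros lie within $C/N$ of the centre line of this strip.

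Let $|\operatorname{Re}u-\gamma/2|\le w/2$. Choose representatives of those zeros with imaginary parts within $\pi/2$ of $\operatorname{Im}u$. Map the strip conformally to the unit disc, sending $u$ to $0$. By compactness, the images of the zeros have modulus at most some $\vartheta<1$ depending only on $w$. Schwarz's lemma gives
$$|\Psi(u)|\le10\,\vartheta^{N-2}\le1/2.$$
Now take $u=\gamma-z$. Then $\tilde y(u-\gamma)=-1$, so $|\tilde y(u)|\ge1/2$. Since $\operatorname{Re}u\le\gamma/2$, (11) gives $\gamma/2-\operatorname{Re}u\le C/N$. ∎

*Proof of Proposition 2 for $\gamma<\eta$.* Fix a large even $N$. For $L<\infty$, the operator $U_eU_o$ commutes with $\tilde T$. So (9) matches the eigenvalues of the two models by
$$t(-u)=\pm\tilde t(u)/\tilde a(u)^N.$$
The argument of $\tilde a(-iv)$ increases by $\pi$ over $[0,\pi]$. Hence (13) gives $n+\tilde n=N$.

Call $L\in[L_0,\infty)$ *good* if there are a dual eigenvalue $\tilde t$ and a point $z$ such that $\tilde n=N-2$, $\tilde t(0)=-1$, $\tilde t(-z)=0$ and
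$$|\operatorname{Re}z-\gamma/2|<w/2,\qquad\operatorname{dist}\big(\arg S_\eta(z),\ \pi/2+\pi\mathbb Z\big)<\pi/4.\tag{17}$$
The set of good $L$ is open. This follows from continuity of the eigenvalues and Hurwitz's theorem, since $\tilde n$ and $\tilde t(0)$ are locally constant.

It is also closed. For good $L$, the matching eigenvalue $t$ has $n=2$. Its zeros are $z$ and $\eta-\bar z$, which are distinct because $w<\eta-\gamma$. Part 2 of Theorem A at $u=0$ gives
$$1=t(0)^2=\big(S_\eta(z)/\overline{S_\eta(z)}\big)^2e^{2g(0)}.$$
Together with Lemma 4, this improves (17) to
$$|\operatorname{Re}z-\gamma/2|\le C/N,\qquad\operatorname{dist}\big(\arg S_\eta(z),\ \pi/2+\pi\mathbb Z\big)\le Ce^{-N/C}.\tag{18}$$
These conditions pass to limits, and they imply (17) for large $N$.

It remains to find one good $L$. At $L=\infty$ the dual model is a six-vertex model. Let $|j\rangle$ have a single down spin, at site $j$. The matrix $\tilde T$ leaves this spin in place with weight $\tilde a^{N-1}\tilde b+\tilde a\tilde b^{N-1}$. It moves the spin by $m+1$ sites with weight $\tilde b^m\tilde a^{N-2-m}$, for $0\le m\le N-2$. So $\sum_j(-1)^j|j\rangle$ has the eigenvalue
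$$\tilde t(u)=\tilde a^{N-1}\tilde b+\tilde a\tilde b^{N-1}-\frac{\tilde a^{N-1}+\tilde b^{N-1}}{\tilde a+\tilde b}
=-\frac{\tilde a^N\cosh(u+\gamma/2)+\tilde b^N\cosh(u-3\gamma/2)}{\cosh(u-\gamma/2)}.$$
Here $\tilde t(0)=-1$, and $|\tilde b/\tilde a|<1$ for $\operatorname{Re}u\le0$. For large $N$ the $\tilde a^N$ term dominates on the imaginary axis, and (13) gives $\tilde n=N-2$. By Rouché's theorem, $\tilde t$ has a zero $-z$ with $z\to(\gamma+i\pi)/2$ as $N\to\infty$. Moreover $\arg S_\eta(z)\to\arg\sinh z$ as $\eta\to\infty$. By continuity, for our fixed large $N$, all sufficiently large $L$ are good.

By connectedness, $L_0$ is good. There (18) and (4) give $z\to z_-$ modulo $i\pi$ as $N\to\infty$. The other zero tends to $z_+$. ∎

## 7. Proofs of the main results

**Theorem C.** Take the logarithmic derivative at $u=0$ in part 2 of Theorem A. Since $e_0=-J_z-\kappa'(0)$, every eigenvalue of $H$ has the form
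$$E=Ne_0+\sum_{j=1}^n\operatorname{Re}\varepsilon(z_j)+O(e^{-N/C}),$$
with an error uniform over the spectrum. By part 1 of Theorem A and (5), each summand is at least $\Delta/2-C/N>0$.

For even $N$, exactly two states have $n=0$, and all others have $n\ge2$. This proves the statement on $E_0,E_1$ and gives $E_2-E_0\ge\Delta-C/N$. The state of Proposition 2 has energy $Ne_0+\Delta+o(1)$. So $E_2-E_0\to\Delta$.

For odd $N$, the number $n$ is odd. By symmetry, at least one zero lies on $\operatorname{Re}z=\eta/2$. By (5) with $\alpha=1$, it contributes at least $2K_\eta(1-k)/\pi$. By part 4 of Theorem A, states with $n=1$ approach this value. ∎

**Theorem B, part 1.** Fix $0<u<\eta$. For $z$ inside $\mathcal C$, the function $S_\eta(\cdot-z)\,S_\eta(\cdot-\eta+\bar z)$ is holomorphic and nonconstant, with modulus $1$ on $\partial\mathcal C$. By the maximum principle and compactness, its modulus at $u$ is at most some $\theta^2<1$, uniformly for $\gamma/4\le\operatorname{Re}z\le\eta-\gamma/4$. Theorem A then gives
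$$|t(u)|\le\kappa(u)^Ne^{\delta_N}\theta^n.$$

For large even $N$, the two eigenvalues with $n=0$ are therefore strictly larger in modulus than all others. One of them is positive, by the Perron–Frobenius theorem. The other is real, because $T(u)$ is a real matrix. For even $M$, they contribute $2e^{O(M\delta_N)}$ to $Z_{M,N}/\kappa^{MN}$, and at least $2e^{-M\delta_N}$. For $M\ge N$, the remaining eigenvalues contribute in absolute value at most
$$2e^{M\delta_N}\sum_{n\ge2}\binom Nn\theta^{nM}=o(e^{-M\delta_N}).$$
This proves the expansion. The case $M<N$ is covered by $Z_{M,N}=Z_{N,M}$.

On even tori, $Z_{M,N}$ is invariant under permutations and sign changes of the four numbers $(a\pm b)/2$, $(c\pm d)/2$; see [10] and [4, §10.2]. If their moduli are distinct and nonzero, these symmetries bring the weights into the region $a,b,d>0$, $c>a+b+d$. So the limit is established on a dense set of positive weights. The functions $(MN)^{-1}\log Z_{M,N}$ are $1$-Lipschitz in the logarithms of the weights, for the maximum norm. Hence the limit exists for all positive weights and is the continuous extension. ∎

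**Theorem B, part 2.** The first assertion follows from $|\operatorname{Re}g|\le\delta_N$. By (2) and part 1 of Theorem A, every zero satisfies
$$|S_\eta(\eta/2-z_j)|\le\Big|S_\eta\Big(\frac{\eta-\gamma+i\pi}2\Big)\Big|+\frac CN<1.$$
This bounds $\Lambda_2/\Lambda_0$ from above. The state of Proposition 2 attains the bound in the limit.

For $\tau=\sigma^x$, the number $n$ is odd, so some zero lies on $\operatorname{Re}z=\eta/2$. Its factor is at most $\sqrt{k_\eta}$, and the other factors are less than $1$. By part 4 of Theorem A, the value $\sqrt{k_\eta}$ is attained in the limit. ∎

**Corollary D.** As $\ell\to0$, the modular transformation gives
$$1-k_\ell\sim8e^{-\pi^2/(2\ell)},\qquad K_\ell\sim\frac{\pi^2}{4\ell},\qquad S_\ell(\ell x)\to\tan\frac{\pi x}2\quad(0\le x<1).$$
Let $J_z\downarrow J_x$. By (1), we have $L\to0$, $\eta/L\to\mu/\pi$ and $J_z-J_x\asymp e^{-\pi^2/L}$. In the formula for $\Delta$, the number $\alpha_*$ stays bounded away from $0$. Both $K_\eta$ and the scale of the couplings in §2 are of order $1/L$. So the gap at fixed $J_x$ is of order
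$$e^{-\pi^2/(2\eta)}=(J_z-J_x)^{\pi/(2\mu)+o(1)}.\qquad∎$$
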